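\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}
\title[Inelasticity of collisions for the quartic KdV equation]{On the decay of multi-solitons and the inelasticity of all soliton collisions for the quartic Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quartic generalized KdV equation has no pure multi-solitons: a solution that converges in $H^1(\R)$ to a sum of solitons of distinct speeds, both as $t\to-\infty$ and as $t\to+\infty$, is a single soliton. The numbers, speeds and positions of the incoming and outgoing solitons are arbitrary. Earlier results required close speeds, or two solitons of very different sizes. The obstruction lies in the decay on the right. An incoming multi-soliton keeps the right tail of its slowest soliton for all times, while the right tail of an outgoing one always contains a term that oscillates or has the wrong sign.
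\end{abstract}
\maketitle

\section{Introduction}

This paper is about the collision of solitary waves for the $k$-generalized Korteweg-de Vries equation
\begin{equation}\label{gkdv}
\partial_tu+\partial_x^3u+u^k\partial_xu=0,\qquad x,t\in\R,\quad k\in\Z^+,
\end{equation}
in the quartic case $k=3$. This is the only power for which the equation is $L^2$-subcritical and is not one of the integrable models $k=1,2$. For $k=3$ the initial value problem is globally well-posed in $H^1(\R)$, and higher regularity persists \cite{KPV}. The solitons are the solutions $Q_c(x-ct-x_0)$, where $c>0$, $x_0\in\R$ and
\[
Q_c(y)=c^{1/3}Q(\sqrt c\,y),\qquad Q^3(y)=10\sech^2(3y/2).
\]
A real solution $u\in C(\R:H^1(\R))$ is called an \emph{$N$-soliton at $+\infty$} if there are $0<c_1<\dots<c_N$ and $x_1,\dots,x_N\in\R$ such that
\begin{equation}\label{multi}
\lim_{t\to+\infty}\Big\|u(\cdot,t)-\sum_{j=1}^NR_j(\cdot,t)\Big\|_{H^1}=0,\qquad R_j(x,t)=Q_{c_j}(x-c_jt-x_j).
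\end{equation}
An $N$-soliton at $-\infty$ is defined in the same way. The symmetry $u(x,t)\mapsto u(-x,-t)$ exchanges the two notions and preserves the speeds. A solution that is a multi-soliton at both ends is called \emph{pure}.

For $k=1,2$ there are explicit pure $N$-solitons with any prescribed speeds (see \cite{Mi}). They account for the elastic collisions observed by Zabusky and Kruskal \cite{ZK}. In the quartic case multi-solitons at one end were constructed by Martel.

\begin{TA}[\cite{Ma}]
Let $k=3$. Given $0<c_1<\dots<c_N$ and $x_1,\dots,x_N\in\R$, exactly one $H^1$ solution of \eqref{gkdv} satisfies \eqref{multi}. It belongs to $C(\R:H^m(\R))$ for every $m$, and \eqref{multi} holds in every $H^m(\R)$.
\end{TA}

The basic question about these solutions is whether any of them, with $N\ge2$, comes through the collisions without shedding radiation. The expected answer is no (see the survey \cite{Ma2}). Martel and Merle proved this for two solitons when $c_1/c_2$ is sufficiently small \cite{MM1}, and when $c_1/c_2$ is sufficiently close to $1$ \cite{MM2}, by describing the collision in detail. Mu\~noz \cite{Mu} treated general nonlinearities in the first regime. To our knowledge, the only result that covers an explicit range of speeds is the following one.

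\begin{TB}[\cite{MM3}]
Let $k=3$ and let $u$ be an $N$-soliton at $+\infty$, $N\ge2$, with
\[
\sum_{j=1}^{N-1}\Big(1-\frac{c_j}{c_N}\Big)^2<\frac1{16}.
\]
Then $u$ is not a multi-soliton at $-\infty$.
\end{TB}

For two solitons this is the range $3/4<c_1/c_2<1$. Our main result answers the question for every number of solitons and all speeds.

\begin{theorem}\label{t1}
Let $k=3$. If a solution $u$ of \eqref{gkdv} is an $N_+$-soliton at $+\infty$ and an $N_-$-soliton at $-\infty$, with $N_\pm\ge1$, then $N_+=N_-=1$ and $u$ is a soliton.
\end{theorem}

We shall deduce Theorem \ref{t1} from the one-sided way in which \eqref{gkdv} propagates decay. Kato \cite{Ka} showed that the space $L^2(e^{\beta x}dx)$, $\beta>0$, is preserved forward in time. Isaza, Linares and Ponce \cite{ILP} proved the same for polynomial decay and for regularity on the right, and showed that the corresponding properties on the left are in general lost. Those results hold for every $k$. The next two theorems show that, for multi-solitons, the decay on the right distinguishes $k=3$ from the integrable powers.

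The first one says that a multi-soliton at $-\infty$ never loses the tail of its slowest soliton.

\begin{theorem}\label{t2}
Let $k=3$ and let $u$ be an $N$-soliton at $-\infty$, $N\ge2$, with solitons $R_1,\dots,R_N$ of speeds $c_1<\dots<c_N$. Then for every $t\in\R$ and $0<\beta<2\sqrt{c_2}$,
\[
u(\cdot,t)-R_1(\cdot,t)\in L^2(e^{\beta x}dx).
\]
\end{theorem}

The second one, which is the core of the paper, says that a multi-soliton at $+\infty$ never has such a tail.

\begin{theorem}\label{t3}
Let $k=3$ and let $u$ be an $N$-soliton at $+\infty$, $N\ge2$, with speeds $c_1<\dots<c_N$. Let $R$ be any soliton, or $R=0$. Then for every $t\in\R$ and $\beta>\sqrt{c_2}$,
\[
u(\cdot,t)-R(\cdot,t)\notin L^2(e^{\beta x}dx).
\]
\end{theorem}

Theorem \ref{t1} follows directly. If $N_+=1$ or $N_-=1$, then $u$ is a soliton by the uniqueness in Theorem A. Otherwise, let $c_2^\pm$ be the second smallest speed at $\pm\infty$. Replacing $u$ by $u(-x,-t)$ if necessary, we may assume $c_2^+\le c_2^-$. Then Theorems \ref{t2} and \ref{t3} contradict each other for $\beta=\frac32(c_2^-)^{1/2}$.

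Theorem \ref{t3} also applies to data with no structure on the left.

\begin{corollary}
Let $k=3$. Suppose that, on some half-line $(b,\infty)$, the datum $u_0\in H^1(\R)$ vanishes or coincides with a translate of some $Q_c$. Then the corresponding solution is not an $N$-soliton at $+\infty$ for any $N\ge2$.
\end{corollary}

\underline{Remarks:} (a) The proof of Theorem \ref{t3} does not describe the collision. We expand the multi-soliton to all exponential orders as $t\to+\infty$. Between the solitons the expansion is generated by linear waves $e^{\gamma^3t-\gamma x}$, and each soliton scatters these waves. When $c_2>\frac43c_1$, the left tail of $R_2$ is reflected by $R_1$ into waves with
\[
\gamma=\tfrac12\big(\sqrt{c_2}\pm i\sqrt{3c_2-4c_1}\big).
\]
We show that the faster solitons cannot remove all the oscillating waves of slow decay, whatever coincidences occur among their speeds and positions. If there are no such waves, a positivity argument produces a real wave with negative amplitude.

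(b) The idea of contradicting the decay on the right is due to Martel and Merle \cite{MM3}, as is the real exponent $\gamma_0$ of Section 4. Approximate solutions of high exponential order are a familiar tool (see, for example, \cite{DM}). The transformation \eqref{darboux} is an instance of the Darboux--Moutard transformation \cite{AN}. The absence of unstable eigenvalues in Lemma \ref{solve} is known from \cite{PW}. Lemma \ref{mono} is in the spirit of Ziglin's use of branching to prove non-integrability \cite{Zi}, and Lemma \ref{cone} was suggested by the theory of oscillation kernels \cite{GK}.

(c) Theorem \ref{t1} gives no lower bound for the size of the radiation. We also make no claim for $k\ge4$, since the proofs of Lemmas \ref{solve}, \ref{cone} and \ref{positive} use the size of the potential in \eqref{reduced}.

(d) From now on $k=3$.

Section 2 contains the analysis of the equation linearized at one soliton and the expansion of a multi-soliton. Theorem \ref{t2} is proved in Section 3, and Theorem \ref{t3} in Section 4.

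\section{Preliminaries}

\noindent\underline{The characteristic roots.}
For $c>0$ and $\re\lambda>0$ consider the equation
\begin{equation}\label{cubic}
c\gamma-\gamma^3=\lambda.
\end{equation}
With $\gamma=a+ib$ it reads
\begin{equation}\label{reim}
\re\lambda=a(c-a^2+3b^2),\qquad \im\lambda=b(c-3a^2+b^2).
\end{equation}
Thus no root lies on the imaginary axis. For small $\lambda$ the roots are $\lambda/c$ and $\pm\sqrt c-\lambda/(2c)$, up to $O(\lambda^2)$. By continuity they can always be labelled so that
\[
\re\gamma_3<0<\re\gamma_1\le\re\gamma_2.
\]
We set
\[
a_c(\lambda)=\re\gamma_1 ,
\]
which is a continuous function of $\lambda$. If $\lambda$ is real, so is $\gamma_3$. By \eqref{reim}, the number $\nu=-\re\gamma_3$ satisfies
\begin{equation}\label{nu}
\nu(\nu^2-c)\ge\re\lambda,\qquad\text{and in particular}\quad\nu>\sqrt c .
\end{equation}
If $\gamma$ is one root of \eqref{cubic}, the other two are
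\begin{equation}\label{others}
\tfrac12\big(-\gamma\pm\sqrt{4c-3\gamma^2}\big).
\end{equation}

\begin{lemma}\label{roots}
Let $\re\lambda>0$ and $\lambda\notin\R$.
\begin{enumerate}
\item[(i)] No root is real, and $\re\gamma_1<\re\gamma_2$. Moreover $\im\gamma_1$ has the sign of $\im\lambda$, and $\im\gamma_2$ has the opposite sign.
\item[(ii)] $a_c(\lambda)\le a_c(\re\lambda)$. If $\lambda$ is a sum of two or more numbers with positive real parts, then one of them, $\mu$, is non-real and satisfies $a_c(\mu)<a_c(\lambda)$.
\item[(iii)] Let $c'>0$ and $\lambda'=c'\gamma-\gamma^3$, where
\[
\gamma=\gamma_1,\ c'>c,\qquad\text{or}\qquad \gamma=\gamma_2,\ c'<c,\qquad\text{or}\qquad\gamma=\gamma_3,\ c'>c.
\]
Assume that $\lambda'=0$ or $\re\lambda'>0$. Then $\lambda'\notin\R$ and $a_{c'}(\lambda')\le a_c(\lambda)$. The inequality is strict in the last two cases.
\end{enumerate}
\end{lemma}

\begin{proof}
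(i) A real root would make $\lambda$ real. If $\re\gamma_1=\re\gamma_2$, the imaginary part of $\gamma_1^2+\gamma_1\gamma_2+\gamma_2^2=c$ gives $\gamma_2=\bar\gamma_1$, and then $\gamma_3$ is real. Hence the roots are analytic in each of the two open quadrants, and their imaginary parts have constant signs there. The signs are read off for small $\lambda$.

(ii) Write $\gamma_1=a+ib$ and $d=c-3a^2$. By (i) and \eqref{reim}, $d+b^2>0$. Since $d\gamma_1/d\lambda=(c-3\gamma_1^2)^{-1}$, we have
\begin{align*}
|c-3\gamma_1^2|^2\,\frac{\partial a_c}{\partial\im\lambda}&=-6ab,\\
|c-3\gamma_1^2|^2\,\frac{d}{d\ell}a_c(\ell\lambda)\Big|_{\ell=1}&=a\big(d^2+3b^4+2a^2(d+3b^2)\big)>0 .
\end{align*}
So $a_c$, which is even in $\im\lambda$, decreases with $|\im\lambda|$ and increases strictly along rays. This gives the first claim. For the second, let $\mu$ be a summand with the largest $|\arg\mu|$, and put $\ell=\re\lambda/\re\mu>1$. Then $0<|\im\lambda|\le\ell|\im\mu|$, so $a_c(\lambda)\ge a_c(\ell\mu)>a_c(\mu)$.

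(iii) In the first two cases $\im\lambda'=\im\lambda+(c'-c)\im\gamma\neq0$ by (i). In the third case $\lambda'$ is non-real because it has a non-real root with negative real part.

In the first case the inequality holds because $\gamma_1$ is still a root. For the other two, note that $\gamma^2\notin\R$, so that $\rho(c)=\re\sqrt{4c-3\gamma^2}>0$ is strictly increasing in $c$. By \eqref{others}, in the second case
\[
2a_{c'}(\lambda')\le\rho(c')-\re\gamma<\rho(c)-\re\gamma=2a_c(\lambda),
\]
and in the third case
\[
2a_{c'}(\lambda')=-\re\gamma-\rho(c')<-\re\gamma-\rho(c)=2a_c(\lambda).\qedhere
\]
\end{proof}

\noindent\underline{The linearized equation.}
Let $\B$ be the algebra of smooth functions $A:\R\to\C$ that have, at each end $y\to\pm\infty$, an expansion
\[
A(y)\sim\sum_\gamma p_\gamma(y)e^{-\gamma y}
\]
with polynomial coefficients. This means that for every $K$ only finitely many terms have $\pm\re\gamma\le K$, and that $A$ differs from their sum by a function which is $O(e^{-K|y|})$ with all its derivatives. The expansion is unique.

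The numbers $\gamma$ with $p_\gamma\ne0$ are the \emph{exponents} of $A$ at $\pm\infty$. The \emph{leading} exponents are those that minimize $\pm\re\gamma$. We call $A$ \emph{decaying} if all its exponents at $\pm\infty$ have $\pm\re\gamma>0$. This is equivalent to $A\in L^2(\R)$. The function $Q_c$ belongs to $\B$. Its exponents have the form $\pm(1+3n)\sqrt c$, $n\ge0$, and its leading coefficients are positive constants.

A function $e^{-\lambda t}A(x-ct)$ solves \eqref{gkdv} linearized at $Q_c(x-ct)$ exactly when
\begin{equation}\label{ode}
M_cA=\lambda A,\qquad M_cA:=A'''-cA'+(Q_c^3A)'.
\end{equation}
Scaling reduces this equation to $c=1$, with $\lambda$ replaced by $c^{-3/2}\lambda$. We take $c=1$ in the proofs of the next four lemmas.

Put $s=\sech^2(3y/2)$ and $\tau=\tanh(3y/2)$, and define
\begin{equation}\label{darboux}
\mathcal D=\partial^2+2\tau\,\partial+1+5s .
\end{equation}
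Using $\tau'=\frac32s$, $s'=-3s\tau$ and $\tau^2=1-s$, one finds that $\mathcal DM_1$ and $(\partial^3+(s-1)\partial)\mathcal D$ are both equal to
\[
\partial^5+2\tau\partial^4+15s\,\partial^3-(70s+2)\tau\,\partial^2-(235s^2-155s+1)\partial+(390s^2-120s)\tau .
\]
Hence, if $M_1A=\lambda A$, then $\psi=\mathcal DA$ solves
\begin{equation}\label{reduced}
\psi'''-(1-s)\psi'=\lambda\psi .
\end{equation}
The gain is that $1-s\ge0$. At $\pm\infty$ the operator $\mathcal D$ tends to $(\partial\pm1)^2$. Since $\pm1$ are not roots of \eqref{cubic}, it does not annihilate a leading term whose exponent is a root.

\begin{lemma}\label{solve}
Let $\re\lambda>0$ and $g\in\B$.
\begin{enumerate}
\item[(i)] Every solution of $(M_c-\lambda)A=g$ belongs to $\B$. Each of its exponents at $\pm\infty$ has the form $\gamma\pm3n\sqrt c$, $n\ge0$, where $\gamma$ is an exponent of $A$ that is also a root of \eqref{cubic} or an exponent of $g$.
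\item[(ii)] If $g$ is decaying, there is exactly one decaying solution.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Gronwall's inequality, $A$ and its derivatives have a common exponential rate of growth. Write the equation as
\[
A'''-A'-\lambda A=g-10(sA)'.
\]
If $A$ has an expansion with remainder $O(e^{-K|y|})$, the right side has one with remainder $O(e^{-(K+2)|y|})$. Variation of constants then expands $A$ with remainder $O(e^{-(K+1)|y|})$. Iterating gives $A\in\B$. Comparing the two sides shows that an exponent of $A$ which is neither a root nor an exponent of $g$ is the sum of an exponent of $A$ and an exponent of $s$.

(ii) The operator $M_1-\lambda:H^3\to L^2$ is a compact perturbation of the isomorphism $\partial^3-\partial-\lambda$. So it suffices to prove that it is injective. If $A\neq0$ is in its kernel, then $\psi=\mathcal DA$ is decaying, and $\psi\ne0$ because the leading exponents of $A$ are roots. Multiplying \eqref{reduced} by $\bar\psi'$ gives
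\[
\lambda\int\psi\bar\psi'\,dy=-\int\big(|\psi''|^2+(1-s)|\psi'|^2\big)\,dy<0 .
\]
The integral on the left is purely imaginary. This contradicts $\re\lambda>0$.
\end{proof}

In particular, if the three roots have distinct real parts, a nonzero solution of \eqref{ode} behaves at each end like a nonzero constant times one of the functions $e^{-\gamma_iy}$. The next three lemmas relate the two ends.

\begin{lemma}\label{mono}
Let $\lambda>0$ be such that $\gamma_1$ and $\gamma_2$ are non-real. If $A\ne0$ solves \eqref{ode} and tends to $0$ at $-\infty$, then $\gamma_1$ or $\gamma_2$ is an exponent of $A$ at $+\infty$.
\end{lemma}

\begin{proof}
In the variable $\zeta=e^{3y}$ we have $s=4\zeta/(1+\zeta)^2$. The only singular points of \eqref{ode} are $0$, $-1$ and $\infty$, and they are regular. No two roots differ by a real number. Frobenius' method therefore gives two bases of solutions $e^{-\gamma_iy}g_i^\pm(\zeta)$, $i=1,2,3$. Here $g_i^-$ is holomorphic in $|\zeta|<1$, $g_i^+$ is holomorphic in $1<|\zeta|\le\infty$, and $g_i^-(0)=g_i^+(\infty)=1$.

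Let $g=e^{\gamma_3y}A$. It continues holomorphically to $\C\setminus(-\infty,0]$, and by hypothesis it is a multiple of $g_3^-$. If the conclusion fails, it is also a multiple of $g_3^+$. Then $g$ is single-valued and holomorphic on the Riemann sphere minus $\{-1\}$. Since $-1$ is a regular singular point, $g$ is meromorphic there, and its order $n\in\Z$ solves the indicial equation.

Near $y_0=i\pi/3$ we have $10s\sim-\frac{40}9(y-y_0)^{-2}$. The indicial equation is thus
\[
(n-2)\big(n(n-1)-\tfrac{40}9\big)=(n-2)\big(n-\tfrac83\big)\big(n+\tfrac53\big)=0 .
\]
Hence $n=2$. So $g$ is holomorphic on the whole sphere and has a zero. This forces $g\equiv0$, a contradiction.
\end{proof}

\begin{lemma}\label{cone}
Let $\re\lambda>0$, $\lambda\notin\R$, and let $A\neq0$ solve \eqref{ode}. If the leading exponent of $A$ at $+\infty$ is $\gamma_2$, then its leading exponent at $-\infty$ is also $\gamma_2$.
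\end{lemma}

\begin{proof}
By conjugation we may assume $\im\lambda<0$, so that $\im\gamma_1<0<\im\gamma_2$. The function $\psi=\mathcal DA$ has the same leading exponents as $A$. Put
\[
z_1=\psi,\quad z_2=-\psi',\quad z_3=\psi'',\quad z_4=-\lambda\psi,\qquad P_i=\im(z_{i+1}\bar z_i),\quad i=1,2,3 .
\]
As $y\to+\infty$, the three ratios $z_{i+1}/z_i$ tend to $\gamma_2$, $\gamma_2$ and $\gamma_2-1/\gamma_2$. These lie in the upper half-plane. So there is a maximal interval $(y_*,\infty)$ on which $P_1,P_2,P_3>0$.

On this interval let $\phi_i\in(0,\pi)$ be the argument of $z_{i+1}/z_i$. The product of the ratios is $-\lambda$. For large $y$ we have $\phi_1,\phi_2<\pi/2$, so the sum of the arguments is less than $2\pi$. By continuity,
\[
\phi_1+\phi_2+\phi_3=\arg(-\lambda)\in(0,\pi)\qquad\text{on }(y_*,\infty).
\]
By \eqref{reduced}, $-z_1'=z_2$, $-z_2'=z_3$ and $-z_3'=(1-s)z_2+z_4$. Therefore
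\begin{align*}
-P_1'&=|z_1z_3|\sin(\phi_1+\phi_2),\\
-P_2'&=|z_2z_4|\sin(\phi_2+\phi_3),\\
-P_3'&=|\lambda z_2z_3|\sin(\phi_1+\phi_3)+(1-s)|z_2z_4|\sin(\phi_2+\phi_3).
\end{align*}
All three quantities are positive, so each $P_i$ increases as $y$ decreases. Hence $y_*=-\infty$, and $P_1$ has a positive lower bound near $-\infty$.

If the leading exponent at $-\infty$ were $\gamma_3$, then $P_1$ would tend to $0$. If it were $\gamma_1$, then $P_1\sim|\psi|^2\im\gamma_1$ would be negative. So it is $\gamma_2$.
\end{proof}

\begin{lemma}\label{positive}
Let $0<\lambda\le\frac{\sqrt3}8c^{3/2}$. There are $T_1,T_2>0$ with the following property. If $A$ solves \eqref{ode} and
\begin{align*}
A&=\eta e^{-\gamma_2y}+\alpha_-e^{-\gamma_1y}+o(1)&&\text{as }y\to-\infty,\\
A&=\alpha_+e^{-\gamma_1y}+O(e^{-\gamma_2y})&&\text{as }y\to+\infty,
\end{align*}
then $\alpha_-=T_1\alpha_++T_2\,\eta$.
\end{lemma}

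\begin{proof}
The roots are real, with $\gamma_1<1/\sqrt3$ and $\sqrt3/2\le\gamma_2<1$. By \eqref{reduced}, the function $B=-(\mathcal DA)'$ solves
\[
B'''-B'-\lambda B=-(sB)'.
\]
It has asymptotics of the same form as $A$. Its coefficients $\tilde\eta,\tilde\alpha_\pm$ are those of $A$ multiplied by positive factors $\gamma_i(1\mp\gamma_i)^2$. So it suffices to prove the relation for $B$.

Let $g_i=\gamma_i/(3\gamma_i^2-1)$. Then $g_1<0<g_2$ and $g_3<0$. Summing residues gives $\sum g_i=0$, $\sum\gamma_ig_i=1$ and $\sum\gamma_i^2g_i=0$. Hence
\[
G(y)=\begin{cases}g_2e^{-\gamma_2y},&y\ge0,\\ |g_1|e^{-\gamma_1y}+|g_3|e^{-\gamma_3y},&y\le0,\end{cases}
\]
solves $G'''-G'-\lambda G=-\delta_0'$, and
\begin{equation}\label{G}
0<G(y)\le g_2e^{-\gamma_iy},\qquad y\in\R,\quad i=1,2 .
\end{equation}
Since $sB=O(e^{-2|y|})$, the function $G*(sB)$ is $O(e^{-\gamma_2y})$ at $+\infty$. At $-\infty$ it equals $|g_1|e^{-\gamma_1y}\int e^{\gamma_1y'}sB\,dy'+o(1)$. The difference $B-G*(sB)$ is a combination of the functions $e^{-\gamma_iy}$. Comparing asymptotics, we obtain
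\[
B=\tilde\alpha_+e^{-\gamma_1y}+\tilde\eta e^{-\gamma_2y}+G*(sB),\qquad
\tilde\alpha_-=\tilde\alpha_++|g_1|\int e^{\gamma_1y}sB\,dy .
\]

The map $B\mapsto G*(sB)$ preserves positivity. By \eqref{G}, with respect to the norm $\sup|B|/(e^{-\gamma_1y}+e^{-\gamma_2y})$ its operator norm is at most
\[
g_2\int s\,dy\le\frac{2\sqrt3}5\cdot\frac43<1 .
\]
The Neumann series gives $B=\tilde\alpha_+B_1+\tilde\eta B_2$, where $B_1,B_2>0$ depend only on $\lambda$. Inserting this in the formula for $\tilde\alpha_-$ proves the lemma.
\end{proof}

\noindent\underline{A weighted estimate.}
We shall use Kato's estimate \cite{Ka} in the following form. Let $w$ be a real solution, continuous in time with values in $H^3(\R)$, of
\[
\partial_tw+\partial_x^3w+\partial_x(hw)=g,\qquad |h|+|\partial_xh|\le H .
\]
For $K,\epsilon>0$ put $\varphi_\epsilon=e^{2Kx}/(1+\epsilon e^{2Kx})$ and $\|w\|_\epsilon^2=\int w^2\varphi_\epsilon\,dx$. Integration by parts gives
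\[
\frac d{dt}\|w\|_\epsilon^2=-3\int(\partial_xw)^2\varphi_\epsilon'+\int w^2(\varphi_\epsilon'''+h\varphi_\epsilon'-\varphi_\epsilon\partial_xh)+2\int gw\varphi_\epsilon .
\]
Here $\varphi_\epsilon'\ge0$, and $\varphi_\epsilon'+|\varphi_\epsilon'''|\le C\varphi_\epsilon$ uniformly in $\epsilon$. Hence, with $L=L(K,H)$ and $t'\le t$,
\begin{equation}\label{kato}
\|w(t)\|_\epsilon\le e^{L(t-t')}\|w(t')\|_\epsilon+\int_{t'}^te^{L(t-t'')}\|e^{Kx}g(t'')\|_2\,dt'' .
\end{equation}
This applies to the difference of two exact or approximate solutions $u$ and $V$ of \eqref{gkdv}, with $h=\frac14(u+V)(u^2+V^2)$.

\medskip
\noindent\underline{The expansion of a multi-soliton.}
Fix an $N$-soliton $u$ at $+\infty$ with $N\ge2$, and write $\kappa_j=\sqrt{c_j}$ and $y_j=x-c_jt$. The region between $R_i$ and $R_{i+1}$ will be called \emph{gap $i$}. Gap $0$ lies to the left of $R_1$, and gap $N$ lies to the right of $R_N$. To a pair $\xi=(\gamma,\omega)\in\C^2$ we associate the function
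\[
e_\xi=e^{\omega t-\gamma x}=e^{-\lambda_j(\xi)t}e^{-\gamma y_j},\qquad\lambda_j(\xi)=c_j\gamma-\omega .
\]
We call $\lambda_j(\xi)$ the \emph{rate} of $\xi$ at $j$. Note that
\begin{equation}\label{step}
\lambda_{j+1}(\xi)-\lambda_j(\xi)=(c_{j+1}-c_j)\gamma .
\end{equation}

Let $\Lambda_1,\dots,\Lambda_N\subset\C$ and $\Gamma_0,\dots,\Gamma_N\subset\C^2$ be the smallest sets, each closed under addition, such that for $1\le j\le N$:
\begin{itemize}
\item $0\in\Lambda_j$ and $\lambda_j(\Gamma_{j-1}\cup\Gamma_j)\subset\Lambda_j$;
\item if $c_j\gamma-\gamma^3\in\Lambda_j$, then $(\gamma,\gamma^3)$ belongs to $\Gamma_j$ when $\re\gamma>0$, and to $\Gamma_{j-1}$ when $\re\gamma<0$.
\end{itemize}
In particular, $\re\gamma<0$ on $\Gamma_0$ and $\re\gamma>0$ on $\Gamma_N$.

The sets $\Lambda_j$ are generated from $0$ by addition and by two kinds of steps \eqref{step}. A step to the right uses a root with positive real part. A step to the left uses the root with negative real part.

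Let $\delta=\kappa_1\min_j(c_{j+1}-c_j)$. By \eqref{nu}, a step to the left raises the real part by at least $\delta$. A step to the right also raises it, and by at least $\delta$ if it starts from $0$. So every nonzero element of $\Lambda_j$ has real part at least $\delta$. At most $N-1$ steps to the right can be made in succession. It follows, by induction from $r$ to $r+\delta$, that
\begin{equation}\label{finite}
\Lambda_j\cap\{\re\lambda\le r\}\ \text{ is finite for all $j$ and $r$.}
\end{equation}
Nonzero elements of $\Lambda_1$ are sums of results of steps to the left. Together with \eqref{nu}, this gives
\begin{equation}\label{first}
\begin{gathered}
\re\lambda\ge\kappa_2(c_2-c_1)\quad\text{for }\lambda\in\Lambda_1\setminus\{0\},\\
\re\gamma\le-\kappa_2\quad\text{for }\xi\in\Gamma_0\text{ with }\lambda_1(\xi)\ne0 .
\end{gathered}
\end{equation}
For $1\le i<N$, a pair $\xi\in\Gamma_i$ is determined by its two rates, and $\re(\lambda_i(\xi)+\lambda_{i+1}(\xi))\ge\delta$.

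Near $R_j$ we look for a formal solution
\[
I_j=\sum_{\lambda\in\Lambda_j}e^{-\lambda t}A_{j,\lambda}(y_j,t),\qquad A_{j,0}=Q_{c_j}(y_j-x_j),
\]
where $A_{j,\lambda}\in\B[t]$ is a polynomial in $t$ with coefficients in $\B$. Let $M_j$ now denote the operator $M_{c_j}$ translated by $x_j$. Equation \eqref{gkdv} becomes, for $\lambda\ne0$,
\begin{equation}\label{inner}
(\partial_t+M_j-\lambda)A_{j,\lambda}=-\frac14\,\partial_y\sum A_{j,\mu_1}A_{j,\mu_2}A_{j,\mu_3}A_{j,\mu_4}.
\end{equation}
The sum is over $\mu_1+\dots+\mu_4=\lambda$ with at least two nonzero summands. It is finite and involves only rates with real part smaller than $\re\lambda$.

\begin{proposition}\label{formal}
There are solutions $A_{j,\lambda}\in\B[t]$ of \eqref{inner}, and polynomials $p_{i,\xi}(x,t)$ for $\xi\in\Gamma_i$, such that for all $j$ and $\lambda\in\Lambda_j$
\begin{equation}\label{match}
e^{-\lambda t}A_{j,\lambda}(y_j,t)\sim\sum_{\xi\in\Gamma_i,\ \lambda_j(\xi)=\lambda}p_{i,\xi}\,e_\xi ,
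\end{equation}
with $i=j$ as $y_j\to+\infty$ and $i=j-1$ as $y_j\to-\infty$. Moreover $A_{j,\bar\lambda}=\overline{A_{j,\lambda}}$.
\end{proposition}

The content of \eqref{match} is that $I_j$ and $I_{j+1}$ have the same expansion in gap $j$.

\begin{proof}
We argue by induction on $r=\re\lambda$, as \eqref{finite} allows. For $r=0$, formula \eqref{match} defines $p_{i,\xi}$ whenever $\xi$ has rate $0$ at a soliton adjacent to gap $i$. No pair has two such rates.

Let $r>0$. Assume that the $A_{j,\lambda}$ with $\re\lambda<r$ have been constructed, together with the $p_{i,\xi}$ that appear in \eqref{match} for these $\lambda$. Expanding their equations as $y_j\to\pm\infty$, we see that each of these polynomials satisfies
\begin{equation}\label{gap}
\big(\partial_t+\omega+(\partial_x-\gamma)^3\big)p_{i,\xi}=-\frac14(\partial_x-\gamma)\sum_{\xi_1+\dots+\xi_4=\xi}p_{i,\xi_1}p_{i,\xi_2}p_{i,\xi_3}p_{i,\xi_4}.
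\end{equation}

First consider $\xi\in\Gamma_i$, $1\le i<N$, whose two rates both have real part $r$. Then $\re\gamma=0$ and $\re\omega=-r$. So $\omega\ne\gamma^3$, and the operator on the left of \eqref{gap} is invertible on polynomials. Each summand $\xi_n$ on the right has a rate with real part less than $r$. We can therefore define $p_{i,\xi}$ by \eqref{gap}.

Now fix $j$ and $\lambda\in\Lambda_j$ with $\re\lambda=r$. Consider the pairs of rate $\lambda$ at $j$ that do not decay away from $R_j$. These are the pairs in $\Gamma_j$ with $\re\gamma\le0$ and those in $\Gamma_{j-1}$ with $\re\gamma\ge0$. By \eqref{step}, their other rate has real part at most $r$. So they are finite in number, and their polynomials are already defined and satisfy \eqref{gap}. Using real cut-off functions, choose $A^0\in\B[t]$ such that $e^{-\lambda t}A^0$ equals the sum of these terms $p_{i,\xi}e_\xi$ near the corresponding end.

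Insert $A^0$ in \eqref{inner} and expand the error at either end. For a non-decaying pair $\xi$, the coefficient of $e_\xi$ is the difference of the two sides of \eqref{gap}. Indeed, the decompositions of $\xi$ with at least two nonzero rates at $j$ come from the right side of \eqref{inner}. In the remaining decompositions three summands come from $A_{j,0}$. The fourth is then non-decaying, so it is included in $A^0$. Hence the error is decaying.

By Lemma \ref{solve}(ii), applied from the highest power of $t$ downward, we can add a decaying element of $\B[t]$ to $A^0$ and obtain a solution $A_{j,\lambda}$ of \eqref{inner}. By Lemma \ref{solve}(i), its expansions contain only pairs from $\Gamma_{j-1}$ and $\Gamma_j$. We use \eqref{match} to define $p_{i,\xi}$ for the decaying pairs. The other rate of such a pair, if there is one, has real part greater than $r$. So no polynomial is defined twice. Finally, the whole construction commutes with complex conjugation.
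\end{proof}

Let $I_j^r$ be the real, finite sum obtained from $I_j$ by keeping the terms with $\re\lambda\le r$. Put $\sigma_j=(c_j+c_{j+1})/2$. Take $\theta\in C^\infty(\R)$ with $\theta=0$ on $(-\infty,-1]$ and $\theta=1$ on $[1,\infty)$, and define
\[
U_r=I_1^r+\sum_{j=1}^{N-1}\theta(x-\sigma_jt)\,(I_{j+1}^r-I_j^r),\qquad
E_r=\partial_tU_r+\partial_x^3U_r+U_r^3\partial_xU_r .
\]

\begin{proposition}\label{approx}
There is $C_0$ such that for every sufficiently large $r$ there are $t_r,C_r>0$ with
\[
\|U_r(t)\|_{H^3}\le C_0,\qquad\|E_r(t)\|_{H^2}+\|u(t)-U_r(t)\|_{H^2}\le C_re^{-rt/2},\qquad t\ge t_r .
\]
\end{proposition}

\begin{proof}
For large $t$, the function $I_j^r$ is used only where $\sigma_{j-1}t-1\le x\le\sigma_jt+1$. There is no lower limit if $j=1$ and no upper limit if $j=N$.

All rates have nonnegative real parts. By \eqref{step}, for $j<N$ the exponents of $A_{j,\lambda}$ at $+\infty$ thus satisfy $(c_{j+1}-c_j)\re\gamma\ge-\re\lambda$. The analogous bound holds at $-\infty$. Hence, on the region just described,
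\[
e^{-\lambda t}A_{j,\lambda}(y_j,t)=O\big(t^me^{-t\re\lambda/2}\big)
\]
for some $m$. The same holds for derivatives, and there is additional exponential decay in $|y_j|$ in gaps $0$ and $N$. It follows that $U_r-\sum R_j\to0$ in $H^3$, which gives the first estimate.

By \eqref{inner}, the error of $I_j^r$ in \eqref{gkdv} is a finite sum of derivatives of products whose total rate has real part greater than $r$. So it is $O(e^{-rt/2})$ in $H^2$ of the region.

On $|x-\sigma_jt|\le1$ we replace $I_j^r$ and $I_{j+1}^r$ by sufficiently long partial sums of \eqref{match}, with errors $O(e^{-rt/2})$. The pairs whose two rates have real part at most $r$ cancel in the difference. For the remaining pairs,
\[
|e_\xi|\le C\exp\big(-\tfrac t2\re(\lambda_j(\xi)+\lambda_{j+1}(\xi))\big),\qquad\re(\lambda_j(\xi)+\lambda_{j+1}(\xi))>r .
\]
So $I_{j+1}^r-I_j^r$ and its derivatives are $O(e^{-rt/2})$ there. This proves the bound on $E_r$.

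Let $u_n$ be the solution of \eqref{gkdv} with $u_n(n)=U_r(n)$, and let $w=u_n-U_r$. As long as $\|w\|_{H^2}\le1$ and $\|U_r\|_{H^3}\le C_0$, the usual energy estimate gives
\[
\Big|\frac d{dt}\|w\|_{H^2}\Big|\le C_1\|w\|_{H^2}+\|E_r\|_{H^2},
\]
where $C_1$ depends only on $C_0$. Take $r>2C_1$ and integrate backward from $t=n$. A continuity argument yields $\|w(t)\|_{H^2}\le C_re^{-rt/2}\le1$ on $[t_r,n]$, with $t_r$ and $C_r$ independent of $n$.

For $n'>n$, the $L^2$ estimate for differences of solutions gives
\[
\|u_{n'}(t)-u_n(t)\|_2\le C_re^{C_2(n-t)}e^{-rn/2},\qquad t_r\le t\le n,
\]
with $C_2=C_2(C_0)$. If also $r>2C_2$, then by interpolation $u_n$ converges in $H^1$ to a solution that satisfies the same $H^2$ bound. This solution satisfies \eqref{multi}, so it equals $u$ by Theorem A.
\end{proof}

\section{Proof of Theorem \ref{t2}}

Let $K=\beta/2<\kappa_2$. We apply the construction of Section 2 to $u(-x,-t)$, which is an $N$-soliton at $+\infty$.

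Fix $K'\in(K,\kappa_2)$. By \eqref{first}, the coefficients of $A_{1,\lambda}$ with $\lambda\ne0$, and their derivatives, are $O(e^{K'y})$ as $y\to-\infty$. For large $t$ and $x\le c_1t$ we have $U_r=I_1^r$ and $e^{-Kx}\le e^{-Ky_1}$. In this region every product that appears in $E_r$ has a factor of nonzero rate. For $x\ge c_1t$ we have $e^{-Kx}\le1$. Therefore, after increasing $t_r$ and $C_r$,
\begin{equation}\label{weighted}
\|e^{-Kx}E_r(t)\|_2\le C_re^{-rt/2},\qquad e^{-Kx}\big(U_r-A_{1,0}\big)(t)\in L^2(\R),\qquad t\ge t_r .
\end{equation}

Put $V(x,t)=U_r(-x,-t)$ and $w=u-V$ for $t\le-t_r$. By Proposition \ref{approx}, estimate \eqref{kato} holds for $w$ with a constant $L$ independent of $r$. Choose $r>2L$. Since $\varphi_\epsilon\le1/\epsilon$, for $t'<t\le-t_r$ we get
\[
\|w(t)\|_\epsilon\le C_r\epsilon^{-1/2}e^{L(t-t')}e^{rt'/2}+C_r\int_{t'}^te^{L(t-t'')}e^{rt''/2}\,dt'' .
\]
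Let $t'\to-\infty$, and then $\epsilon\to0$. This shows that $e^{Kx}w(t)\in L^2(\R)$. By \eqref{weighted}, $e^{Kx}(u-R_1)(t)\in L^2(\R)$ for all $t\le-t_r$. Finally, \eqref{kato} applied to $u-R_1$, with $g=0$, extends this to all later times. \qed

\section{Proof of Theorem \ref{t3}}

We use the expansion of $u$ given by Proposition \ref{formal}. A rate $\lambda$ is \emph{active at $j$} if $A_{j,\lambda}\ne0$. A pair $\xi$ is \emph{active in gap $i$} if $p_{i,\xi}\ne0$. Coefficients whose indices lie outside $\Lambda_j$ or $\Gamma_i$ are understood to be zero. We write $a_j=a_{c_j}$. Three facts follow from \eqref{inner} and \eqref{match}.

\begin{enumerate}
\item[(F1)] If a pair is active in a gap, then its rates at the adjacent solitons are active.
\item[(F2)] Let $\gamma$ be a root of $c_j\gamma-\gamma^3=\lambda$. If $\gamma$ is an exponent at $+\infty$ of some coefficient of $A_{j,\lambda}$, then $(\gamma,\gamma^3)$ is active in gap $j$. The same holds with $-\infty$ and gap $j-1$.
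\item[(F3)] Call $\lambda\neq0$ \emph{primitive at $j$} if it is not a sum of two or more nonzero rates active at $j$. In that case the right side of \eqref{inner} vanishes. So the coefficient $A$ of the highest power of $t$ in $A_{j,\lambda}$ solves $M_jA=\lambda A$.
\end{enumerate}

The main step is to find a term on the far right that cannot occur in the tail of a soliton.

\begin{proposition}\label{main}
There is a pair $\xi=(\gamma,\gamma^3)$, active in gap $N$, with $\re\gamma\le\kappa_2/2$, such that either $\gamma\notin\R$ or $p_{N,\xi}$ is a negative constant.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of all $(j,\lambda)$ such that $\lambda$ is non-real, $\lambda$ is active at $j$, and $a_j(\lambda)\le\kappa_2/2$.

\medskip
\noindent\underline{Case $\mathcal T\ne\emptyset$.}
Define
\[
\Phi(j,\lambda)=\re\lambda+(c_N-c_j)\,a_j(\lambda).
\]
Choose $\Phi_0$ so that $\mathcal T_0=\mathcal T\cap\{\Phi\le\Phi_0\}$ is not empty. This set is finite by \eqref{finite}. Among its elements with the smallest value of $a_j(\lambda)$, choose one, $(j,\lambda)$, with the largest $j$.

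The rate $\lambda$ is primitive at $j$. Otherwise Lemma \ref{roots}(ii) would give a non-real active rate $\mu$ with $a_j(\mu)<a_j(\lambda)$ and $\re\mu<\re\lambda$. Then $(j,\mu)$ would belong to $\mathcal T_0$, against our choice.

Let $A\ne0$ be the solution of $M_jA=\lambda A$ given by (F3). By Lemma \ref{cone}, at least one of the following holds:
\begin{enumerate}
\item[(1)] $\gamma=\gamma_1$ is an exponent of $A$ at $+\infty$;
\item[(2)] $\gamma=\gamma_2$ is an exponent of $A$ at $-\infty$;
\item[(3)] $\gamma=\gamma_3$ is an exponent of $A$ at $+\infty$.
\end{enumerate}
By (F2), the pair $(\gamma,\gamma^3)$ is active in the corresponding gap. If (1) holds and $j=N$, this is the required pair.

Suppose that we are in any other situation. Put $j'=j+1$ in cases (1) and (3), and $j'=j-1$ in case (2). Then $1\le j'\le N$, because $\re\gamma<0$ on $\Gamma_0$ and $\re\gamma>0$ on $\Gamma_N$. By (F1), the rate $\lambda'=c_{j'}\gamma-\gamma^3$ is active at $j'$. By Lemma \ref{roots}(iii), it is non-real and $a_{j'}(\lambda')\le a_j(\lambda)$. Moreover, in all three cases
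\[
\Phi(j',\lambda')-\Phi(j,\lambda)\le(c_{j'}-c_j)\big(\re\gamma-a_j(\lambda)\big)\le0 .
\]
Hence $(j',\lambda')\in\mathcal T_0$. In cases (2) and (3) we have $a_{j'}(\lambda')<a_j(\lambda)$, and in case (1) we have $j'>j$. Each possibility contradicts the choice of $(j,\lambda)$.

\medskip
\noindent\underline{Case $\mathcal T=\emptyset$.}

\smallskip
\emph{Step 1: $3c_2\le4c_1$.}
The left tail of $R_2$ makes $(-\kappa_2,-\kappa_2^3)$ active in gap $1$. So $\lambda=\kappa_2(c_2-c_1)$ is active at $1$. It is primitive there by \eqref{first}. By \eqref{others}, the roots of $c_1\gamma-\gamma^3=\lambda$ are
\[
-\kappa_2\qquad\text{and}\qquad\tfrac12\big(\kappa_2\pm\sqrt{4c_1-3c_2}\big).
\]
Suppose that $3c_2>4c_1$. The solution given by (F3) tends to $0$ at $-\infty$, so Lemma \ref{mono} applies to it. Thus a pair $(\gamma,\gamma^3)$ with $\gamma\notin\R$ and $\re\gamma=\kappa_2/2$ is active in gap $1$. Its rate at $2$ is $\lambda'=\lambda+(c_2-c_1)\gamma$. This rate is non-real and active, and $a_2(\lambda')\le\kappa_2/2$. This contradicts $\mathcal T=\emptyset$.

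\smallskip
\emph{Step 2: the smallest real exponent.}
The right tail of $R_1$ makes $\kappa_1(c_2-c_1)$ active at $2$. The positive roots for this rate are $\kappa_1$ and
\[
\gamma_0=\tfrac12\big(\sqrt{4c_2-3c_1}-\kappa_1\big).
\]
By Step 1, $\sqrt3/2\le\kappa_1/\kappa_2<1$. Consequently
\begin{equation}\label{g0}
\gamma_0\le\frac{\sqrt7-\sqrt3}4\,\kappa_2<\frac{\kappa_2}2\le\frac{\kappa_1}{\sqrt3},\qquad
c_2\gamma_0-\gamma_0^3\le\frac{\sqrt3}8\,\kappa_2^3 .
\end{equation}

Let $a$ be the smallest $\gamma>0$ such that, for some $j$, the number $c_j\gamma-\gamma^3$ is a nonzero rate active at $j$. It exists by \eqref{finite}, and $a\le\gamma_0$. Put
\[
\mu_j=c_ja-a^3,\qquad\text{so that}\quad0<\mu_1<\dots<\mu_N .
\]
By definition, $\mu_j$ is active at $j$ for at least one $j$. The function $z-z^3$ increases on $[0,1/\sqrt3]$. So \eqref{g0} shows that $a=a_j(\mu_j)$ for all $j$, and that
\begin{equation}\label{range}
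\mu_j\le\frac{\sqrt3}8\,\kappa_j^3\qquad\text{for }j\ge2 .
\end{equation}

We claim that
\begin{equation}\label{minimal}
\re\lambda\ge\mu_j\quad\text{for every nonzero rate $\lambda$ active at $j$.}
\end{equation}
Indeed, if $\re\lambda<\mu_j$, then the roots for $\re\lambda$ are real and $a_j(\re\lambda)<a$. For real $\lambda$ this contradicts the definition of $a$. For non-real $\lambda$, Lemma \ref{roots}(ii) gives $a_j(\lambda)<a<\kappa_2/2$, which contradicts $\mathcal T=\emptyset$. This proves \eqref{minimal}. In particular, $\mu_j$ is primitive at $j$.

\smallskip
\emph{Step 3: the other two roots.}
Fix $j$, and let $\gamma_1=a$, $\gamma_2$, $\gamma_3$ be the roots of $c_j\gamma-\gamma^3=\mu_j$.

Suppose that $(\gamma_3,\gamma_3^3)$ is active in gap $j$. Then $j<N$. The rate of this pair at $j+1$ is active, and it is less than $\mu_j<\mu_{j+1}$. By \eqref{minimal} that rate is $0$. So $\gamma_3=-\kappa_{j+1}$ and $\mu_j=\kappa_{j+1}(c_{j+1}-c_j)$. But the right tail of $R_j$ makes the rate $\kappa_j(c_{j+1}-c_j)<\mu_j$ active at $j+1$. This contradicts \eqref{minimal}. Hence $(\gamma_3,\gamma_3^3)$ is not active in gap $j$.

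Suppose that $(\gamma_2,\gamma_2^3)$ is active in gap $j-1$. Then $j\ge2$, and the rate of this pair at $j-1$ is
\[
\mu_j-(c_j-c_{j-1})\gamma_2<\mu_j-(c_j-c_{j-1})a=\mu_{j-1}.
\]
By \eqref{minimal} this rate is $0$. So $\gamma_2=\kappa_{j-1}$, and the term in question is the leading term of the right tail of $R_{j-1}$. In all cases, therefore, the polynomial of $(\gamma_2,\gamma_2^3)$ in gap $j-1$ is a constant $\eta_j\ge0$, and $\eta_1=0$.

\smallskip
\emph{Step 4: the sign.}
Let $\alpha_i$ be the polynomial of $(a,a^3)$ in gap $i$. Then $\alpha_0=0$. We show by induction that every $\alpha_i$ is a constant.

Assume that $\alpha_{j-1}$ is constant. If $A_{j,\mu_j}$ had positive degree in $t$, its top coefficient would solve $M_jA=\mu_jA$. By Step 3 it would have neither of the exponents $\gamma_1,\gamma_2$ at $-\infty$, and it would not have the exponent $\gamma_3$ at $+\infty$. It would thus be decaying, which Lemma \ref{solve}(ii) forbids. So $A_{j,\mu_j}$ is independent of $t$ and solves $M_jA=\mu_jA$. Since $\gamma_3$ is absent at $+\infty$, the polynomial $\alpha_j$ is a constant.

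The same argument shows that
\begin{equation}\label{zero}
\alpha_{j-1}=\eta_j=0\quad\Longrightarrow\quad A_{j,\mu_j}=0 .
\end{equation}
In particular $\alpha_1=0$.

Let $j\ge2$. By Step 3 and Lemma \ref{solve}(i), the function $A_{j,\mu_j}$ has the asymptotics required in Lemma \ref{positive}. That lemma applies because of \eqref{range}. The translation by $x_j$ only multiplies the coefficients by positive numbers. We obtain
\[
\alpha_{j-1}=T_{1,j}\,\alpha_j+T_{2,j}\,\eta_j,\qquad T_{1,j},T_{2,j}>0 .
\]
By induction, $\alpha_j\le0$ for all $j$. If $\alpha_N=0$, the same relations, read backward, force all the $\alpha_j$ and $\eta_j$ to vanish. By \eqref{zero}, no $\mu_j$ would then be active, contrary to Step 2. Hence $\alpha_N<0$, and $(a,a^3)$ is the required pair.
\end{proof}

\noindent\underline{End of the proof of Theorem \ref{t3}.}
Let $K=\beta/2>\kappa_2/2$. Suppose that $e^{Kx}(u-R)(t_0)\in L^2(\R)$ for some $t_0$. By Theorem A, $u$ is bounded in $H^2$ on $[t_0,\infty)$. So \eqref{kato} gives
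\begin{equation}\label{forward}
\|e^{Kx}(u-R)(t)\|_2\le Ce^{Lt},\qquad t\ge t_0 .
\end{equation}

Let $\xi_*=(\gamma_*,\gamma_*^3)$ be the pair given by Proposition \ref{main}. Since $\re\gamma_*<K$, we can choose $v$, larger than $c_N$ and than the speed of $R$, such that
\[
\re(v\gamma_*-\gamma_*^3)<\rho:=Kv-L .
\]
We compare $u$ and $R$ on the moving window $x=vt+z$, $0\le z\le1$. By \eqref{forward}, $u-R=O(e^{-\rho t})$ in $L^2_z(0,1)$.

Take $r>2\rho$ large enough for Proposition \ref{approx}. Then $u-I_N^r=O(e^{-\rho t})$ on the window. Also $0\le\re\lambda_N(\xi_*)<\rho<r$, so $\xi_*$ occurs in the expansion of $I_N^r$.

On the window, $I_N^r$ and $R$ agree up to $O(e^{-\rho t})$ with finite partial sums of their expansions at $+\infty$. We take these partial sums long enough to contain all the terms with $\re\gamma\le K$. Their difference is a finite sum $\sum_\xi q_\xi(x,t)e_\xi$ with polynomial coefficients, and
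\[
\sum_{\xi=(\gamma,\omega)}q_\xi(vt+z,t)\,e^{-\gamma z}\,e^{-(v\gamma-\omega)t}=O(e^{-\rho t})\qquad\text{in }L^2_z(0,1).
\]
The Laplace transform in $t$ of the left side therefore has no poles with real part greater than $-\rho$. So the terms with $v\gamma-\omega=v\gamma_*-\gamma_*^3$ add up to zero. These terms have distinct values of $\gamma$, and the functions $z^ne^{-\gamma z}$ are linearly independent. Hence $q_{\xi_*}=0$.

In other words, $p_{N,\xi_*}\ne0$ is the coefficient of $e_{\xi_*}$ in the right tail of $R$. In particular $R\ne0$. If $R$ has speed $\kappa^2$, $\kappa>0$, the pairs in its tail have the form $(n\kappa,n\kappa^3)$ with $n\in\Z^+$. The only one of the form $(\gamma,\gamma^3)$ is $(\kappa,\kappa^3)$. It is real, and its coefficient is positive. This contradicts Proposition \ref{main} and proves Theorem \ref{t3}. \qed

\end{document}
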